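\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[The H\"older exponent of a measure]{The optimal H\"older exponent for complex Monge-Amp\`ere equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a positive Radon measure on a strongly pseudoconvex domain $\Omega\Subset\C^n$, $n\ge2$. We determine the best exponent for which the solutions of $(dd^cu)^n=\nu$, $\nu\le\mu$, with zero boundary values satisfy a uniform H\"older estimate on $\bar\Omega$. It equals $\tau/n$, where $\delta^\tau$ is the rate at which the mass given by $\mu$ to $\delta$-neighbourhoods of algebraic hypersurfaces decays. The estimate is sharp up to a power of $|\log\delta|$, and nothing is assumed on the support or the total mass of $\mu$. The main step is a complex substitute for Alexandrov's maximum principle, in which convex sections are replaced by tubes around hypersurfaces of polylogarithmic degree.
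\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The complex Monge-Amp\`ere equation is the case $m=n$ of the complex Hessian equation $(dd^cu)^m\wedge\beta^{n-m}=\mu$. In geometry and dynamics its right hand side is often a singular measure, and H\"older continuity is then the natural regularity to look for. Many sufficient conditions are known. The purpose of this paper is to compute the exponent from the measure.

\subsection{Statement of the problem}

Let $\Omega\Subset\C^n$, $n\ge2$, be a smooth strongly pseudoconvex domain. We write $dd^c=i\partial\bar\partial$, $\beta=dd^c|z|^2$ and $\MA(u)=(dd^cu)^n$.

\smallskip
{\it The Dirichlet problem:} Given a positive Radon measure $\mu$ on $\Omega$ and $g\in\mathcal C^0(\partial\Omega)$, find $U$ such that
\begin{equation}\label{eq:Dir}
U\in\mathcal{PSH}(\Omega)\cap\mathcal C^0(\bar\Omega),\qquad \MA(U)=\mu,\qquad U|_{\partial\Omega}=g .
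\end{equation}
There is at most one solution, denoted by $U_{\mu,g}$.

The H\"older continuous subsolution problem, as formulated in \cite{BZ20}, has two parts. The first asks whether the solution is H\"older continuous when a H\"older continuous subsolution exists. The second asks for its exponent. A subsolution provides only an upper bound for the right hand side, so any estimate derived from it holds uniformly for all smaller measures. This leads to the number
\[
\alpha(\mu):=\sup\big\{\alpha\in\,]0,1[\ ;\ (U_{\nu,0})_{0\le\nu\le\mu}\text{ exists and is bounded in }\mathcal C^\alpha(\bar\Omega)\big\},
\]
with the convention $\sup\emptyset=0$.

\smallskip
{\it The H\"older exponent problem:} Compute $\alpha(\mu)$ from the way $\mu$ distributes its mass.

\smallskip
For $n=1$ one tests $\mu$ on discs. For $n\ge2$ balls do not suffice, since the area measure of a complex hyperplane has no bounded potential. We solve the problem for every $\mu$.

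\subsection{Known results}

Bedford and Taylor \cite{BT76} proved that $U_{\mu,g}\in\mathcal C^\alpha(\bar\Omega)$ when $g\in\mathcal C^{2\alpha}$ and $\mu=f^n\beta^n$ with $f\in\mathcal C^\alpha$. For densities in $L^p$, continuity is due to Ko\l odziej \cite{Kol98}. H\"older continuity was obtained in \cite{GKZ08}, and in \cite{DDGHKZ14} on compact K\"ahler manifolds, with exponents up to $2/(nq+1)$, where $1/p+1/q=1$. Examples going back to Pli\'s \cite{Pl05} show that $2/(nq)$ cannot be exceeded. Measures dominated by Hausdorff measures are treated in \cite{Hi10,Ch17}, and volumes of generic real submanifolds in \cite{Vu18}.

Dinh and Nguy\^en \cite{DN14} showed that, on a compact K\"ahler manifold, a measure has a H\"older continuous potential if and only if it acts in a H\"older continuous way on quasi-plurisubharmonic functions. See also \cite{DKN22}, and \cite{DK26} for Hessian measures. These criteria are functional, and they do not identify the exponent.

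The subsolution problem was raised in \cite{DGZ16} and solved by N.C.~Nguyen \cite{N18,N20}. For Hessian equations it was solved by Benali and Zeriahi \cite{BZ20}; see also \cite{CZ20,KN24}. For a subsolution of class $\mathcal C^\gamma$, the exponent found in \cite{BZ20} contains the factor $(\gamma/2)^m$.

\subsection{Main new results}

Let $\rho$ be a smooth defining function of $\Omega$, strictly plurisubharmonic near $\bar\Omega$. Put $t:=-\rho$, and assume $t\le1/2$. For a large constant $R_0$ and $x\in\Omega$ set
\[
\|\xi\|_x^2:=R_0^2\Big(\frac{|\xi|^2}{t(x)}+\frac{|\partial\rho(x)\cdot\xi|^2}{t(x)^2}\Big),\qquad K_r(x):=\{y\,;\ \|y-x\|_x<r\}.
\]
The {\it box} $K(x):=K_1(x)$ is comparable to a Kobayashi ball of fixed radius. For a closed set $Z$ put $Z^\delta:=\{y\,;\ \dist(y,Z)\le\delta\}$. By a {\it hypersurface} we always mean an algebraic hypersurface of $\C^n$. We consider the tube condition
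\begin{equation}\label{eq:T}
\mu\big(K(x)\cap Z^\delta\big)\le A\,(\deg Z)^A\,\delta^\tau
\end{equation}
for all $x\in\Omega$, all hypersurfaces $Z$ and all $\delta>0$. We define
\[
\tau(\mu):=\sup\{\tau>0\,;\ \eqref{eq:T}\text{ holds for some }A\ge1\}.
\]
If $\mu$ has compact support, the boxes can be omitted from \eqref{eq:T}. Parallel hyperplanes show that $\tau(\mu)\le2$ when $\mu\ne0$.

Our first result says that an oscillation of size $\kappa$ at scale $\delta$, unless it comes from the boundary, forces a mass $\kappa^n$ in a single tube of width $2\delta$. Here $u_\delta$ denotes the standard radial regularization of $u$, and $C_1$ is a constant depending only on $\Omega$.

\medskip
{\bf Theorem A.} {\it Let $a,c\in\,]0,1]$. There exist $N=N(n,a)$ and $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, $\kappa>0$, and let $u$ be a continuous plurisubharmonic function on $\Omega$ such that:

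\smallskip
$(a)$ $|u(x)-u(y)|\le\kappa\,(|x-y|/\delta)^a$ whenever $|x-y|\le\delta$;

$(b)$ if $t(x)\ge\delta$, there is a real affine function $\lambda$ such that $|u-\lambda|\le\kappa\,t(x)/\delta$ on $K_8(x)$;

$(c)$ $u_\delta-u\le c\kappa/10$ on $\{t=C_1\delta\}$, and $u_\delta-u\ge c\kappa$ at some point of $\{t>C_1\delta\}$.

\smallskip
\noindent Then there are a point $x\in\Omega$ and a hypersurface $Z$ with $\deg Z\le|\log\delta|^N$ such that
\[
\int_{K(x)\cap Z^{2\delta}}(dd^cu)^n\ \ge\ \kappa^n\,|\log\delta|^{-N}.
\]}

The degree of $Z$ does not depend on the ratio $\|u\|_\infty/\kappa$, which in applications is a negative power of $\delta$. This is what allows us to reach the exact exponent.

\medskip
{\bf Theorem B.} {\it Let $\mu$ be a positive Radon measure on $\Omega$, of finite or infinite mass, and let $0<\alpha<1$.

\smallskip
1) Assume that $n\alpha\le2$ and that \eqref{eq:T} holds with $\tau=n\alpha$. Then for every $g\in\mathcal C^{2\alpha}(\partial\Omega)$ the problem \eqref{eq:Dir} has a solution $U$, and
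\[
|U(x)-U(y)|\le C\,|x-y|^\alpha\,\big|\log|x-y|\big|^{N'}\qquad\text{for }|x-y|\le1/2 .
\]
The constants $C$ and $N'$ depend only on $\Omega$, $\alpha$, $A$ and $\|g\|_{\mathcal C^{2\alpha}}$.

\smallskip
2) Conversely, assume that the solutions $U_{\nu,0}$, $\nu\le\mu$, exist and are bounded in $\mathcal C^\alpha(\bar\Omega)$. Then for all $x$, $Z$ and $\delta\le1/2$,
\[
\mu\big(K(x)\cap Z^\delta\big)\le C\,(\deg Z)^n\,\delta^{n\alpha}\,|\log\delta|^{n(n-1)} .
\]}

For $\alpha=1/2$ the class $\mathcal C^{2\alpha}$ is the Lipschitz class, and for $\alpha>1/2$ it is $\mathcal C^{1,2\alpha-1}$.

\medskip
{\bf Corollary C.} {\it For every nonzero positive Radon measure $\mu$ on $\Omega$,
\[
\alpha(\mu)=\frac{\tau(\mu)}{n}.
\]
Moreover, if $\mu\le\MA(\varphi)$ for some plurisubharmonic $\varphi\in\mathcal C^\gamma(\bar\Omega)$, $0<\gamma\le1$, then $\tau(\mu)\ge\gamma$. In particular the solution $U_{\mu,0}$ exists and is H\"older continuous if and only if $\tau(\mu)>0$. Its own exponent then lies between $\tau(\mu)/n$ and $\tau(\mu)$.}

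\medskip
Finding the exponent thus becomes a question of measuring tubes. Examples are given in Section~\ref{sec:ex}. For instance, the area measure of a sphere in $\C^2$ has exponent exactly $3/4$, a value which neither balls nor complex lines detect. Our method uses plurisubharmonicity in an essential way, and we do not obtain the corresponding formula for Hessian equations with $1<m<n$.

\smallskip
{\it Idea of the proof of Theorem A:} For the real Monge-Amp\`ere equation one would apply Alexandrov's estimate on a section of $u$, as in Caffarelli's theory \cite{Caf90}. Our sections are the unit balls of an auxiliary K\"ahler metric $\omega$. It solves a twisted K\"ahler-Einstein equation, and its potential is close to a large multiple of $u$. Regularization by such equations is due to Berman \cite{Ber19} and is also used in \cite{BZ20}. Here we exploit the lower bound that it gives on the Ricci curvature.

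-- The comparison principle and a mean value inequality yield a ball $B$ in which the set $\{u_\delta-u>c\kappa/10\}$ has mass about $\kappa^n$ at least. The volume of the balls is bounded below through capacities, in the spirit of \cite{GPSS24}.

-- Most of this mass lies within $\delta$ of the zeros of a random holomorphic function, built as in Demailly's approximation theorem \cite{De92}. Since $B$ has bounded volume, the zeros near $B$ have a neighbourhood of small capacity. They are therefore close to a hypersurface of low degree.

\smallskip
{\it Idea of the proof of Theorem B:} We apply Theorem A at the scale where the H\"older quotient of $U$ is nearly maximal. Gluing local solutions on the boxes gives a barrier at the boundary. For the converse we compare a potential with its translates along the hypersurface.

\section{Preliminary results}

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on the fixed data ($\Omega$, the exponents, and the constants in the hypotheses).

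\subsection{Boxes}

Put $\beta_x:=dd^c_z\|z\|_x^2$. Taylor's formula gives the following facts when $R_0$ is large.

\smallskip
(B1) If $\|y-x\|_x\le100$, then $y\in\Omega$, and the ratios $t(y)/t(x)$ and $\|\cdot\|_y/\|\cdot\|_x$ lie in $[1/2,2]$.

(B2) On $K_8(x)$ the form $\beta_x$ is comparable to $dd^c(-\log t)$, and $\beta\lesssim\beta_x\lesssim t(x)^{-2}\beta$.

(B3) $K_8(x)$ has diameter $\lesssim t(x)^{1/2}$ and lies within distance $\lesssim t(x)$ of a complex hyperplane.

\smallskip
Choose a maximal set $\mathcal P\subset\Omega$ for which the sets $K_{1/10}(p)$, $p\in\mathcal P$, are disjoint. By (B1) the boxes $K(p)$ cover $\Omega$, and each $K_8(x)$ meets a bounded number of the $K_8(p)$. Hence $\mathcal P$ is a union of finitely many families $\mathcal P_1,\dots,\mathcal P_J$, in each of which the sets $K_8(p)$ are disjoint. We fix $C_1\ge2$ so large that
\begin{equation}\label{eq:C1}
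t(x)\ge C_1\delta/2\ \text{ and }\ |\xi|\le4\delta\quad\Longrightarrow\quad\|\xi\|_x\le1/10 .
\end{equation}

\subsection{Classical tools}

We use freely the comparison principle, the Chern-Levine-Nirenberg inequalities and the continuity of $\MA$ under uniform convergence (see \cite{GZ17}). The Bedford-Taylor capacity is denoted by $\Capa$. We also need the following results.

\smallskip
(T1) If $g\in\mathcal C^{2\alpha}(\partial\Omega)$, then $U_{0,g}\in\mathcal C^\alpha(\bar\Omega)$, with a norm controlled by that of $g$ \cite{BT76}. If $g$ is smooth and $\mu$ has a smooth positive density on $\bar\Omega$, then $U_{\mu,g}\in\mathcal C^\infty(\bar\Omega)$ \cite{CKNS85}.

(T2) The area of a hypersurface $Z$ in a ball of radius $r$ is $\lesssim(\deg Z)\,r^{2n-2}$. It is $\gtrsim r^{2n-2}$ if the centre lies on $Z$.

(T3) (Ohsawa-Takegoshi; see \cite{De12}.) Let $v$ be plurisubharmonic on a pseudoconvex domain $D\subset\C^n$, and let $z_0\in D$. There is $F\in\mathcal O(D)$ with $|F(z_0)|^2=e^{v(z_0)}$ and
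\[
\int_D|F|^2e^{-v}(1+|z-z_0|^2)^{-n-1}\beta^n\le C_n .
\]

(T4) (Alexander-Taylor \cite{AT84}.) If $E$ is a compact subset of a ball $D$ and $V_E$ is its Siciak extremal function, then $\sup_DV_E\ge c_n\,\Capa(E,D)^{-1/n}$. By affine invariance the same holds when $D=K_r(x)$.

(T5) Let $\omega$ be a K\"ahler metric with $\mathrm{Ric}\,\omega\ge-\omega$ on a compact manifold. Its geodesic balls $B_\omega(x,10)$ have volume at most $C_n$. If $f\ge0$ is Lipschitz and $\Delta_\omega f:=\mathrm{tr}_\omega dd^cf\ge-n$ on $B=B_\omega(x,1)$, then
\[
f(x)\le C_n\Big(1+\frac1{\omega^n(B)}\int_Bf\,\omega^n\Big).
\]
These are Bishop's inequality and the mean value inequality, applied to $1+f$ (see \cite{Li12,SC92}).

\subsection{Two capacity lemmas}

\begin{lemma}\label{lem:sup}
Let $V\in\mathcal{PSH}(\Omega)\cap\mathcal C^0(\bar\Omega)$ vanish on $\partial\Omega$. Put $S=\|V\|_\infty$ and $\mathfrak m=\int_\Omega\MA(V)$, and assume $0<\mathfrak m<\infty$. If $|V(x)-V(y)|\lesssim(1+S)|x-y|^b$ for some $b>0$, then
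\[
S\lesssim\mathfrak m^{1/n}\log(e+1/\mathfrak m).
\]
\end{lemma}

\begin{proof}
We have $V<-S/2$ on a ball of radius $r\gtrsim\min(1,S)^{1/b}$. The capacity of this ball is $\gtrsim\log^{-n}(e+1/r)$. By the comparison principle, $(S/2)^n\Capa(\{V<-S/2\},\Omega)\le\mathfrak m$. Thus $S\lesssim\mathfrak m^{1/n}\log(e+1/S)$. We conclude by distinguishing the cases $S\le\mathfrak m^{1/n}$ and $S>\mathfrak m^{1/n}$.
\end{proof}

\begin{lemma}\label{lem:alg}
Let $Y$ be a nonempty compact set, $T\ge1$ and $\varrho=e^{-T}$. Assume that $Y^\varrho\subset K_2(p)$ and $\Capa(Y^\varrho,K_4(p))\le\Lambda^{-n}$, with $\Lambda$ large. Then there is a hypersurface $Z$ with $\deg Z\le T+2$ such that
\[
\dist(y,Z)\lesssim e^{-c_n\Lambda/2}\qquad\text{for all }y\in Y .
\]
\end{lemma}

\begin{proof}
The extremal function $V$ of $Y^\varrho$ is continuous, plurisubharmonic and of logarithmic growth, and it vanishes on $Y^\varrho$. By (T4) there is $z_0\in\overline{K_4(p)}$ with $V(z_0)\ge c_n\Lambda$. Put $k=\lceil T\rceil$ and apply (T3) on $\C^n$ with $v=2kV$. We obtain a polynomial $P$ of degree at most $k+1$, with $|P(z_0)|\ge e^{kc_n\Lambda}$ and $\int_{Y^\varrho}|P|^2\beta^n\lesssim1$. The mean value inequality gives $|P|\lesssim e^{nT}$ on $Y$.

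Let $Z=\{P=0\}$ and $y\in Y\setminus Z$. Factoring $P$ on the line through $y$ and $z_0$, we get
\[
e^{k(c_n\Lambda-C)}\le\frac{|P(z_0)|}{|P(y)|}\le\Big(1+\frac{|z_0-y|}{\dist(y,Z)}\Big)^{k+1}.
\]
The lemma follows.
\end{proof}

\section{K\"ahler metrics attached to a plurisubharmonic function}\label{sec:metric}

In this section $u$ satisfies conditions $(a)$ and $(b)$ of Theorem A, and $\delta$ is small. Put
\[
\ell:=|\log\delta|,\qquad L:=\ell^4,\qquad\eta:=\delta L^{-1/a}.
\]
After multiplying $u$ by a constant, {\it we assume that $\kappa=L$}. Then $|u(x)-u(y)|\le1$ when $|x-y|\le\eta$. We fix a point $p$ with $t(p)\ge C_1\delta/2$.

\subsection{A twisted K\"ahler-Einstein equation}

\begin{proposition}\label{prop:KE}
There is a K\"ahler form $\omega=\omega_p$ on a complex torus containing $K_8(p)$, with a smooth potential $\psi=\psi_p$ on $K_4(p)$, such that
\[
|\psi-u|\le C_0\,\ell,\qquad10^4\beta_p\le\omega\le C_0\,\eta^{-2}\beta,\qquad\mathrm{Ric}\,\omega\ge-\omega .
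\]
The constant $C_0$ is independent of $u$, $p$ and $\delta$.
\end{proposition}

\begin{proof}
On $K_7(p)$ we have $|u_\eta-u|\le1$, $|\nabla u_\eta|\lesssim\eta^{-1}$ and $|\nabla^2u_\eta|\lesssim\eta^{-2}$. Let $\lambda$ be the affine function given by $(b)$ at $p$, and put $H=Lt(p)/\delta$. Then $|u_\eta-\lambda|\le H$ on $K_7(p)$. This set contains a ball of radius $\gtrsim t(p)$, so $(a)$ and $(b)$ give $|\nabla\lambda|\lesssim L/\delta\le\eta^{-1}$. The function
\[
R(z):=\lambda(z)+H\big(\|z-p\|_p^2-25\big)
\]
satisfies $R\le u_\eta-1$ on $K_4(p)$ and $R\ge u_\eta+1$ on $K_7(p)\setminus K_6(p)$. By (B2), $|\nabla R|\lesssim\eta^{-1}$ and $|\nabla^2R|\lesssim\eta^{-2}$ on $K_7(p)$.

Let $\theta$ be the $dd^c$ of a regularized maximum of $u_\eta$ and $R$, of width $1$. It equals $dd^cu_\eta$ on $K_4(p)$ and $H\beta_p$ outside $K_6(p)$. Hence it extends to a smooth closed form on any torus $\C^n/\Gamma$ into which $K_8(p)$ injects, and
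\[
0\le\theta\lesssim\eta^{-2}\beta .
\]

Put $A_0=10^4n$. By the theorem of Aubin and Yau \cite{Au78,Yau78}, there is a smooth function $\phi$ on the torus such that
\[
\omega:=\theta+A_0\beta_p+dd^c\phi>0,\qquad\omega^n=e^\phi\beta_p^n .
\]
Evaluating this equation at a minimum and at a maximum of $\phi$ gives $0\le\phi\lesssim\ell$. So $\psi:=u_\eta+A_0\|z-p\|_p^2+\phi$ satisfies the first estimate. Next,
\[
\mathrm{Ric}\,\omega=-dd^c\phi=-\omega+\theta+A_0\beta_p\ge-\omega+A_0\beta_p .
\]

We take the Euclidean Laplacian of the equation $\log(\omega^n/\beta_p^n)=\phi$. By the concavity of $\log\det$,
\[
\Delta_\omega(\mathrm{tr}_\beta\,\omega)\ge\mathrm{tr}_\beta\,dd^c\phi=\mathrm{tr}_\beta\,\omega-\mathrm{tr}_\beta(\theta+A_0\beta_p).
\]
At a maximum of $\mathrm{tr}_\beta\,\omega$ this gives $\mathrm{tr}_\beta\,\omega\lesssim\eta^{-2}$.

Finally, let $h=\mathrm{tr}_\omega\beta_p$. Since $\beta_p$ is flat, the Chern-Lu inequality \cite{Lu68} gives
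\[
\Delta_\omega h\ge\langle\mathrm{Ric}\,\omega,\beta_p\rangle_\omega\ge-h+A_0h^2/n .
\]
Hence $h\le n/A_0$, which yields $\omega\ge10^4\beta_p$.
\end{proof}

We normalize lengths so that $\beta_p$ corresponds to $\|\cdot\|_p$. For $x\in K(p)$, the ball $B_\omega(x,10)$ is then contained in $K_{1.1}(p)$. Moreover, Euclidean balls of radius $\varepsilon_0\eta$ have $\omega$-radius less than $1/2$, for a uniform $\varepsilon_0>0$.

\subsection{Capacity estimates in geodesic balls}

The next inequality of Chern-Levine-Nirenberg type needs no information on the curvature, because it uses only Lipschitz cut-off functions.

\begin{lemma}\label{lem:CLN}
Let $G\ge1$ and $v$ be smooth near the closure of $B_\omega(x,r+\frac12)$. Assume that $dd^cG\le\omega$ and that $v$ is plurisubharmonic with $0\le v\le1$. Then
\[
\int_{B_\omega(x,r)}G^{1/2}\,\MA(v)\le C_n\int_{B_\omega(x,r+\frac12)}G^{1/2}\,\omega^n .
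\]
\end{lemma}

\begin{proof}
Let $S=(dd^cv)^j\wedge\omega^{n-1-j}$, and write $\langle f\rangle:=df\wedge d^cf\wedge S$. Let $f$ be Lipschitz with compact support. Integration by parts and the Cauchy-Schwarz inequality give
\[
\int f^2e^v\big(dd^cv\wedge S+\langle v\rangle\big)=-2\int fe^v\,df\wedge d^cv\wedge S\le\int f^2e^v\langle v\rangle+\int e^v\langle f\rangle .
\]
Hence $\int f^2dd^cv\wedge S\le e\int\langle f\rangle$.

Let $\zeta$ be a cut-off function of the distance to $x$, with $0\le\zeta\le1$ and $d\zeta\wedge d^c\zeta\le C_n\omega$. We integrate the positive form $(\omega-dd^cG)\wedge S$ against $\zeta^2G^{-1/2}$ and obtain
\[
\frac12\int\zeta^2G^{-3/2}\langle G\rangle\le\int\zeta^2G^{-1/2}\omega\wedge S+2\int\zeta\,G^{-1/2}d\zeta\wedge d^cG\wedge S .
\]
By the Cauchy-Schwarz inequality, the left hand side is at most $C_n\int_{\mathrm{supp}\,\zeta}G^{1/2}\omega\wedge S$. The choice $f=\zeta G^{1/4}$ now gives
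\[
\int\zeta^2G^{1/2}\,dd^cv\wedge S\le C_n\int_{\mathrm{supp}\,\zeta}G^{1/2}\,\omega\wedge S .
\]
We apply this for $j=n-1,\dots,0$, increasing the radius by $1/(2n)$ at each step.
\end{proof}

\begin{lemma}\label{lem:vol}
For $x\in K(p)$ we have $\omega^n(B_\omega(x,1))\gtrsim\ell^{-n}$.
\end{lemma}

\begin{proof}
Let $v(z)=\varepsilon\ell^{-1}\log(1+|z-x|^2/\eta^2)$, where the constant $\varepsilon>0$ is chosen so that $v\le1$ on $\Omega$. The Monge-Amp\`ere mass of $v$ in $B(x,\varepsilon_0\eta)\subset B_\omega(x,\frac12)$ is $\gtrsim\ell^{-n}$. We apply Lemma \ref{lem:CLN} with $G=1$ and $r=1/2$.
\end{proof}

\section{Monge-Amp\`ere masses of tubes}

This section contains the two estimates which relate oscillations to hypersurfaces, one in each direction.

\subsection{From the modulus of continuity to the mass of tubes}

\begin{lemma}\label{lem:upper}
Let $t(x)\ge C_1\delta$, and let $\varphi$ be continuous and plurisubharmonic on $K_4(x)$. Assume that $|\varphi|\le S$, and that $|\varphi(y)-\varphi(z)|\le\kappa$ when $|y-z|\le3\delta$. Then for every hypersurface $Z$,
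\[
\int_{K(x)\cap Z^\delta}\MA(\varphi)\lesssim(\deg Z)\,S^{n-1}\,\kappa .
\]
\end{lemma}

\begin{proof}
By regularization we may assume that $\varphi$ is smooth. On the product $K_3(x)\times\{|\xi|<4\delta\}$ consider
\[
\Phi(z,\xi)=\varphi(z+\xi),\qquad\Phi_0(z,\xi)=\varphi(z),\qquad\Theta=[Z](z)\wedge\big(\delta^{-2}dd^c|\xi|^2\big)^{n-1}.
\]
Let $\zeta\ge0$ be a cut-off function equal to $1$ on $K_2(x)\times\{|\xi|\le2\delta\}$ and supported in $K_{5/2}(x)\times\{|\xi|\le3\delta\}$. We have $(dd^c\Phi_0)^n\wedge\Theta=0$ for degree reasons. Therefore
\[
\int\zeta\,(dd^c\Phi)^n\wedge\Theta=\sum_{j=0}^{n-1}\int(\Phi-\Phi_0)\,dd^c\zeta\wedge(dd^c\Phi)^j\wedge(dd^c\Phi_0)^{n-1-j}\wedge\Theta .
\]
Choose affine coordinates in which $K(x)$ and $\{|\xi|<\delta\}$ are unit balls. There we may take $\zeta$ with bounded $\mathcal C^2$ norm, and $\Theta$ has mass $\lesssim\deg Z$ by (T2). By the Chern-Levine-Nirenberg inequality, the right hand side is $\lesssim\kappa S^{n-1}\deg Z$.

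In the variables $z$ and $y=z+\xi$, the left hand side equals
\[
\int\Big(\delta^{2-2n}\int_{z\in Z}\zeta(z,y-z)\,\beta^{n-1}\Big)\,\MA(\varphi)(y).
\]
By (T2) and \eqref{eq:C1}, the expression in parentheses is $\gtrsim1$ for $y\in K(x)\cap Z^\delta$.
\end{proof}

\subsection{From geodesic balls to hypersurfaces of low degree}

We return to the setting of Section \ref{sec:metric}.

\begin{proposition}\label{prop:cell}
Let $x_0\in K(p)$, and let $\nu$ be a probability measure carried by
\[
B_\omega(x_0,2)\cap\{u_\delta-u\ge cL/10\}.
\]
If $\delta$ is small, there is a hypersurface $Z$ with $\deg Z\le\ell^{N_1}$ and $\nu(Z^{2\delta})\ge1/2$. Here $N_1=N_1(n,a)$.
\end{proposition}

\begin{proof}
Write $B_r=B_\omega(x_0,r)$. Let $\Xi$ be an $(\varepsilon_0\eta/2)$-dense subset of $\{|\xi|\le\delta\}$, with $\#\Xi\lesssim(\delta/\eta)^{2n}=\ell^{8n/a}$. For $\xi\in\Xi$ put $\psi_\xi=\psi(\cdot-\xi)$ and $\omega_\xi=dd^c\psi_\xi$. The sets $B_r+\xi$ are geodesic balls for $\omega_\xi$. For $r\le10$ they lie in $K_{1.2}(p)$, by \eqref{eq:C1}. By $(a)$, $|\psi_\xi-u|\le2L$ on $K_2(p)$.

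\smallskip
{\it Step 1: a holomorphic function with zeros near most of $\nu$.} Let $(\sigma_j)$ be an orthonormal basis of the space of holomorphic functions in $L^2(K_4(p),e^{-u}\beta^n)$, and put $\mathcal K=\sum|\sigma_j|^2$. By (T3), and by the mean value inequality on balls of radius $\eta$,
\[
u-C\le\log\mathcal K\le u+C\ell\qquad\text{on }K_3(p).
\]
Let $F=\sum a_j\sigma_j$, where the $a_j$ are independent standard complex Gaussian variables. The series converges locally uniformly, almost surely. Put $\gamma=\log|F|^2-u$. For each $z$, the variable $F(z)/\mathcal K(z)^{1/2}$ is a standard Gaussian. Hence, on $K_3(p)$,
\[
\mathbb E\,|\gamma(z)|\lesssim\ell,\qquad\mathbb E\big(|F(z)|^2e^{-u(z)}\big)\le\delta^{-C}.
\]

Suppose that $u_\delta(x)-u(x)\ge cL/10$ and that $F$ has no zero in $\bar B(x,\delta)$. Then $\log|F|^2$ is harmonic on this ball, so
\[
\gamma(x)-\gamma_\delta(x)=u_\delta(x)-u(x)\ge cL/10 .
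\]
For a given $x$, this has probability $\lesssim\ell/L$. By Fubini's theorem and Markov's inequality we can therefore choose $F$ so that:
\begin{enumerate}
\item[(i)] the points within distance $\delta$ of $\{F=0\}$ have $\nu$-measure at least $1/2$;
\item[(ii)] $\int_{K_3(p)}|F|^2e^{-u}\beta^n\le\delta^{-C}$;
\item[(iii)] $\sum_{\xi\in\Xi}\int_{B_4+\xi}|\gamma|\,\omega_\xi^n\lesssim\ell\,\#\Xi$.
\end{enumerate}
For (iii) we used the volume bound in (T5). From (ii) and Cauchy's estimates on balls of radius $\eta$ we obtain
\begin{equation}\label{eq:F}
|F|+|\nabla F|\le\delta^{-C}e^{u/2}\qquad\text{on }K_2(p).
\end{equation}

\smallskip
{\it Step 2: the zeros near $B_2$ have a neighbourhood of small capacity.} Let $Y$ be the set of zeros of $F$ within distance $\delta$ of $\bar B_2$. Let $T\ge\ell^2$, to be chosen below, and put $\varrho=e^{-T}$. By the choice of $\Xi$,
\[
Y^{2\varrho}\subset\bigcup_{\xi\in\Xi}(B_3+\xi).
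\]
By \eqref{eq:F}, we have $\gamma\lesssim\ell$ on $K_2(p)$ and $\gamma\le-T$ on $Y^{2\varrho}$. Put
\[
G_\xi:=3L+\psi_\xi-\log|F|^2 .
\]
Then $dd^cG_\xi\le\omega_\xi$ and $L-\gamma\le G_\xi\le5L-\gamma$. In particular $G_\xi\ge2$ on $K_2(p)$ and $G_\xi\ge T$ on $Y^{2\varrho}$.

Lemma \ref{lem:CLN} applies to $G_\xi$ and $\omega_\xi$: replace $|F|^2$ by $|F|^2+\varepsilon$ and let $\varepsilon\to0$. For any smooth plurisubharmonic $v$ on $K_2(p)$ with $0\le v\le1$, the lemma and (iii) give
\[
T^{1/2}\int_{Y^{2\varrho}}\MA(v)\lesssim\sum_{\xi\in\Xi}\int_{B_4+\xi}G_\xi\,\omega_\xi^n\lesssim L\,\#\Xi .
\]
Regularizing the competitors in the definition of the capacity, we deduce
\[
\Capa(Y^\varrho,K_4(p))\lesssim T^{-1/2}\,\ell^{4+8n/a}.
\]

\smallskip
{\it Step 3: conclusion.} Take $T=\ell^{2(5+2n+8n/a)}$. For small $\delta$ the capacity is at most $\ell^{-2n}$. Lemma \ref{lem:alg}, with $\Lambda=\ell^2$, gives a hypersurface $Z$ with $\deg Z\le T+2$ and $Y\subset Z^\delta$. By (i), $\nu(Z^{2\delta})\ge1/2$.
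\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem A}

We normalize $\kappa=L=\ell^4$ as in Section \ref{sec:metric}. Put
\[
w:=u_\delta-u,\qquad\Omega^*:=\{t>C_1\delta\},\qquad W_r:=\{x\in\Omega^*\,;\ w(x)>r\}.
\]
Put also $r_0:=cL/10$ and $s:=\ell^{5/2}$. By $(a)$ we have $w\le L$. We only use those $p\in\mathcal P$ for which $K(p)$ meets $\Omega^*$. They satisfy $t(p)\ge C_1\delta/2$, so $\omega_p$ and $\psi_p$ are defined.

\smallskip
{\it Step 1: comparing $\MA(u)$ with the volume forms $\omega_p^n$.} Let $0\le\zeta_p\le2$ be smooth, equal to $0$ on $K_3(p)$ and to $2$ near $\partial K_4(p)$, with $dd^c\zeta_p\lesssim\beta_p$. Put $\Lambda=2C_0\ell$. For $1\le j\le J$, let $\tilde u_j$ be equal to
\[
\max\{u,\ \psi_p+\Lambda(1-\zeta_p)\}
\]
on each $K_4(p)$, $p\in\mathcal P_j$, and to $u$ elsewhere. The maximum equals $u$ near $\partial K_4(p)$ and $\psi_p+\Lambda$ on $K_3(p)$. By (B2), the function $\tilde u_j-C\Lambda\log t$ is plurisubharmonic when $C$ is large. Its $dd^c$ is at least $\omega_p$ on $K_3(p)$ for $p\in\mathcal P_j$. Set
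\[
\Psi:=\frac12u_\delta+\frac1{2J}\sum_{j=1}^J\big(\tilde u_j-C\Lambda\log t\big).
\]
On $\overline{\Omega^*}$ we have $0\le\Psi-u-w/2\le C_2\ell^2$.

For $r\ge r_0$, let $O=\{x\in\Omega^*\,;\ \Psi>u+r/2+C_2\ell^2\}$. Then $W_{r+s}\subset O\subset W_r$. By $(c)$, we have $\Psi\le u+r/2+C_2\ell^2$ on $\partial\Omega^*$. The comparison principle gives $\int_O\MA(\Psi)\le\int_O\MA(u)$. Since the sets $K_3(p)$ have bounded overlap,
\begin{equation}\label{eq:comp}
\sum_p\omega_p^n\big(W_{r+s}\cap K_3(p)\big)\lesssim\int_{W_r}\MA(u)\qquad(r\ge r_0).
\end{equation}

\smallskip
{\it Step 2: the sets $W_r$ are thick.} Let $r\ge r_0$ and $x\in W_{r+2s}\cap K(p)$. On $K_3(p)$ define
\[
f:=\big(u_\delta-\psi_p-r-s-C_0\ell\big)_+\ \text{ in }\Omega^*,\qquad f:=0\ \text{ outside }\Omega^* .
\]
By $(c)$, $f$ vanishes near $\partial\Omega^*$. Hence $\Delta_{\omega_p}f\ge-n$. Moreover $f\le L$, $\{f>0\}\subset W_{r+s}$ and $f(x)\ge s/2$. By (T5) and Lemma \ref{lem:vol},
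\begin{equation}\label{eq:thick}
\omega_p^n\big(W_{r+s}\cap B_{\omega_p}(x,1)\big)\gtrsim L^{-1}\omega_p^n\big(B_{\omega_p}(x,1)\big)\gtrsim\ell^{-n-4}.
\end{equation}

\smallskip
{\it Step 3: one ball carries a definite mass.} We claim that there are $p$ and $x_0\in K(p)$ such that
\begin{equation}\label{eq:heavy}
\int_{W_{r_0}\cap B_{\omega_p}(x_0,2)}\MA(u)>\ell^{-n-5}.
\end{equation}
Suppose not, and put $I(r)=\int_{W_r}\MA(u)$. For each $p$ choose a maximal $2$-separated subset of $W_{r+2s}\cap K(p)$ for the metric $\omega_p$. The unit balls centred at these points are disjoint. By \eqref{eq:comp} and \eqref{eq:thick}, the total number of points, over all $p$, is $\lesssim\ell^{n+4}I(r)$. The balls of radius $2$ cover $W_{r+2s}$. Hence, for small $\delta$ and $r\ge r_0$,
\[
I(r+2s)\le C\ell^{-1}I(r)\le e^{-1}I(r).
\]
By $(a)$ and the Chern-Levine-Nirenberg inequality on balls of radius $\delta$, we have $I(r_0)\lesssim L^n\delta^{-2n}\le e^{C\ell}$. We can iterate $\gtrsim L/s=\ell^{3/2}$ times before reaching $r=cL/2$. This gives $I(cL/2)\le e^{-\ell}$.

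On the other hand $W_{cL/2+2s}$ is not empty, by $(c)$. So \eqref{eq:comp} and \eqref{eq:thick} give $I(cL/2)\gtrsim\ell^{-n-4}$. This contradiction proves \eqref{eq:heavy}.

\smallskip
{\it Step 4: conclusion.} Apply Proposition \ref{prop:cell} to the normalized restriction of $\MA(u)$ to $W_{r_0}\cap B_{\omega_p}(x_0,2)$. We get $Z$ with $\deg Z\le\ell^{N_1}$ and
\[
\int_{K_2(p)\cap Z^{2\delta}}\MA(u)\ge\frac12\,\ell^{-n-5}=\frac12\,\kappa^n\,\ell^{-5n-5}.
\]
The set $K_2(p)$ is covered by a bounded number of boxes. The theorem follows with $N=\max(N_1,5n+6)$. \qed

\subsection{Proof of Theorem B}

We first prove 1), in three steps. After a dilation we may assume that $\mathrm{diam}\,\Omega\le1$. Extend $g$ to a function of class $\mathcal C^{2\alpha}$ on $\C^n$. Let $N=N(n,\alpha/2)$ be given by Theorem A, and put
\[
N':=(A+1)N,\qquad\varpi(r):=r^\alpha\big(2N'/\alpha+\log(1/r)\big)^{N'}\quad(0<r\le1).
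\]
Then $\varpi(r)/r^{\alpha/2}$ is increasing and $\varpi(r)/r^\alpha$ is decreasing. Below we also meet measures satisfying \eqref{eq:T} with an additional uniform constant factor. This does not affect $N'$.

\smallskip
{\it Step 1: an a priori estimate.} Assume that $U=U_{\mu,g}$ exists and is Lipschitz on $\bar\Omega$. Put
\[
M:=\sup_{x\ne y}\frac{|U(x)-U(y)|}{\varpi(|x-y|)},\qquad M_\partial:=\sup_\Omega\frac{|U-g|}{\varpi(t)} .
\]
Both numbers are finite. We claim that
\begin{equation}\label{eq:apriori}
M\lesssim1+M_\partial .
\end{equation}
We may assume that $M/(1+M_\partial)$ is large. Choose $x,y$ with $U(y)-U(x)\ge M\varpi(r)/2$, where $r=|x-y|$. Put $\delta=Qr$, where $Q$ is a large constant depending only on $n$ and $\alpha$.

If $\delta$ is bounded below, then $M\lesssim\|U\|_\infty\lesssim1+M_\partial$. If $\delta$ is small and $t(x)\le C_1\delta$, then $U(y)-U(x)\lesssim(1+M_\partial)\varpi(\delta)$, and \eqref{eq:apriori} holds again. So assume that $\delta$ is small and $t(x)>C_1\delta$. Put $\kappa=M\varpi(\delta)$.

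On $B(x,\delta)$ we have $|\nabla U_\delta|\le C_n\kappa/\delta$. For $Q$ large, this gives
\[
|U_\delta(y)-U_\delta(x)|\le C_nQ^{\alpha-1}M\varpi(r)\le M\varpi(r)/4 .
\]
Since $U(y)\le U_\delta(y)$, we obtain, as in \cite{GKZ08,LPT21},
\[
U_\delta(x)-U(x)\ge M\varpi(r)/4\ge c\kappa,\qquad c:=Q^{-\alpha}/4 .
\]
On $\{t=C_1\delta\}$ we have $U_\delta-U\lesssim(1+M_\partial)\varpi(\delta)$, which is less than $c\kappa/10$. So condition $(c)$ of Theorem A holds. Condition $(a)$ holds with $a=\alpha/2$.

To check $(b)$, let $t(z)\ge\delta$. By (B3), on $K_8(z)$ the function $g$ differs from an affine function $\lambda$ by $O(t(z)^\alpha)$. Hence, on $K_8(z)$,
\[
|U-\lambda|\lesssim(1+M_\partial)\,\varpi(t(z))\le(1+M_\partial)\,\varpi(\delta)\,t(z)/\delta ,
\]
and $(b)$ follows because $M/(1+M_\partial)$ is large.

Theorem A and \eqref{eq:T} now give
\[
M^n\varpi(\delta)^n\,|\log\delta|^{-N}\lesssim|\log\delta|^{AN}\,\delta^{n\alpha}.
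\]
Thus $M\lesssim1$, which proves \eqref{eq:apriori}.

\smallskip
{\it Step 2: local potentials.} Let $\nu\ne0$ be a measure on the closed unit ball of $\C^n$ such that $\nu(Z^\delta)\lesssim(\deg Z)^A\delta^{n\alpha}$ for all $Z$ and $\delta$. We claim that there is a continuous plurisubharmonic $V\le0$ on $B(0,4)$ with
\begin{equation}\label{eq:local}
\MA(V)=\nu,\qquad\|V\|_\infty\lesssim\|\nu\|^{1/n}\log(e+1/\|\nu\|).
\end{equation}
Let $\nu_j$ be the sum of $\beta^n/j$ and of the regularization of $\nu$ at scale $1/j$. By (T2), the volume of $Z^\delta\cap B(0,4)$ is $\lesssim(\deg Z)\min(\delta^2,1)$. Since $n\alpha\le2$, the $\nu_j$ satisfy the same tube condition on $B(0,4)$, uniformly in $j$.

Let $V_j$ be the smooth solution on $B(0,4)$ with zero boundary values, and put $S_j=\|V_j\|_\infty$. The comparison principle on $\{2<|z|<4\}$ gives $V_j\ge(1+S_j)(|z|^2-16)$. By \eqref{eq:apriori}, applied to this ball, we get $|V_j(x)-V_j(y)|\lesssim(1+S_j)|x-y|^{\alpha/2}$. Lemma \ref{lem:sup} then bounds $S_j$. A subsequence of $(V_j)$ converges uniformly, and its limit satisfies \eqref{eq:local}.

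\smallskip
{\it Step 3: the boundary estimate and the conclusion.} Assume first that $g$ is smooth and that $\mu$ has a smooth positive density on $\bar\Omega$. Then $U$ is smooth by (T1). Put
\[
\varpi_1(r):=r^\alpha\big(\Lambda_1+\log(1/r)\big).
\]
Since $0<\alpha<1$, for a large constant $\Lambda_1$ we have
\begin{equation}\label{eq:convex}
dd^c\big(-\varpi_1(t)\big)\gtrsim\varpi_1(t)\,dd^c(-\log t).
\end{equation}

Let $p\in\mathcal P$. Transport $\mu|_{K(p)}$ to the unit ball by an affine map. The inverse map has bounded derivative, so the transported measure satisfies the hypothesis of Step 2. Its mass is $\lesssim t(p)^{n\alpha}$, by (B3) and \eqref{eq:T}. We thus obtain a plurisubharmonic function $V_p$ on $K_4(p)$ such that
\[
\MA(V_p)=\mu|_{K(p)},\qquad-S_p\le V_p\le0,\qquad S_p:=C\varpi_1(t(p)).
\]
Take $\zeta_p$ as in the proof of Theorem A, and put $\varphi_p=(V_p+2S_p-2S_p\zeta_p)_+$. This function has compact support in $K_4(p)$ and equals $V_p+2S_p$ on $K_3(p)$. It satisfies $dd^c\varphi_p\ge-CS_p\beta_p$.

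By \eqref{eq:convex} and the bounded overlap of the sets $K_4(p)$, the function
\[
\varphi:=U_{0,g}+\sum_{p\in\mathcal P}\varphi_p-C'\varpi_1(t)
\]
is plurisubharmonic for $C'$ large, and $dd^c\varphi\ge dd^cV_p$ on each $K(p)$. Hence $\MA(\varphi)\ge\mu$. Also $\varphi=g$ on $\partial\Omega$. By the comparison principle,
\[
U_{0,g}-C'\varpi_1(t)\le\varphi\le U\le U_{0,g}.
\]
Together with (T1) this gives $M_\partial\lesssim1$. Then $M\lesssim1$ by \eqref{eq:apriori}.

In the general case, approximate $g$ uniformly by smooth functions $g_j$ which are bounded in $\mathcal C^{2\alpha}$. Let $\mu_j$ be the sum of $\beta^n/j$ and of the regularization of $\mu|_{\{t>1/j\}}$ at a scale $\varepsilon_j\ll1/j$. Translates of hypersurfaces are hypersurfaces of the same degree, and each $K_2(x)$ is covered by a bounded number of boxes. So the $\mu_j$ satisfy \eqref{eq:T} up to a uniform factor. The solutions $U_{\mu_j,g_j}$ therefore have a common modulus of continuity $C\varpi$. Any uniform limit of a subsequence solves \eqref{eq:Dir}. This proves 1).

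\smallskip
We now prove 2). Let $\nu$ be the restriction of $\mu$ to $K(x)\cap Z^\delta$, let $\mathfrak m$ be its mass, and put $V=U_{\nu,0}$. We may assume that $\mathfrak m\ge\delta^n$.

Suppose first that $t(x)<C_1\delta$. Then $|V|\lesssim\delta^\alpha$ on $K_2(x)$, and the Chern-Levine-Nirenberg inequality gives $\mathfrak m\lesssim\delta^{n\alpha}$.

Suppose now that $t(x)\ge C_1\delta$. Lemma \ref{lem:sup} gives $\|V\|_\infty\lesssim\mathfrak m^{1/n}|\log\delta|$. By Lemma \ref{lem:upper},
\[
\mathfrak m\lesssim(\deg Z)\big(\mathfrak m^{1/n}|\log\delta|\big)^{n-1}\delta^\alpha .
\]
This is the required inequality. \qed

\subsection{Proof of Corollary C}

Condition \eqref{eq:T} passes to smaller measures, and to smaller values of $\tau$. So the equality $\alpha(\mu)=\tau(\mu)/n$ follows from the two parts of Theorem B.

Let $\varphi\in\mathcal C^\gamma(\bar\Omega)$ be plurisubharmonic. When $t(x)\ge C_1\delta$, Lemma \ref{lem:upper} gives
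\[
\int_{K(x)\cap Z^\delta}\MA(\varphi)\lesssim(\deg Z)\,\delta^\gamma .
\]
By (B3), $K(x)$ is covered by a bounded number of tubes of width $t(x)/C_1$ around hyperplanes. Its total mass is therefore $\lesssim t(x)^\gamma$, which settles the case $t(x)<C_1\delta$. Hence $\tau(\MA(\varphi))\ge\gamma$. The last assertions follow by taking $\varphi=U_{\mu,0}$. \qed

\subsection{Examples and a question}\label{sec:ex}

\begin{example}
If $\mu$ has a subsolution of class $\mathcal C^\gamma$, then $\alpha(\mu)\ge\gamma/n$. If $0\le f\in L^p(\mu)$ and $1/p+1/q=1$, H\"older's inequality gives $\tau(f\mu)\ge\tau(\mu)/q$. Hence $\alpha(f\mu)\ge\alpha(\mu)/q$ for every $\mu$. Lebesgue measure has $\tau=2$.
\end{example}

\begin{example}
Suppose that $\mu(B(x,r))\lesssim r^{2n-2+\varepsilon}$, with $0<\varepsilon\le2$. By (T2), for $\delta\le1$ the set $Z^\delta\cap\Omega$ is covered by $\lesssim(\deg Z)\,\delta^{2-2n}$ balls of radius $\delta$. So $\alpha(\mu)\ge\varepsilon/n$. Equality holds when $\mu$ is locally the product of Lebesgue measure on $\C^{n-1}$ with an Ahlfors regular measure of dimension $\varepsilon$ on $\C$.
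\end{example}

\begin{example}
Let $\sigma$ be the area measure of the unit sphere of $\C^2$, and let $\Omega=B(0,2)$. We show that $\alpha(\sigma)=3/4$.

Tubes around complex lines have measure $\lesssim\delta^2$. Consider however the conic $z_1^2+z_2^2=1$. For $z=x+iy$ on the sphere we have $z_1^2+z_2^2-1=-2|y|^2+2i\,x\cdot y$. The $\delta$-tube around the conic therefore has measure $\gtrsim\delta^{3/2}$, and $\tau(\sigma)\le3/2$.

Conversely, let $Z$ have degree $d$, and put $h=|z|^2-1$. By (T2),
\[
\sigma(Z^\delta)\lesssim\delta\cdot\mathrm{area}\big(Z\cap\{|h|\le C\delta\}\big).
\]
Outside a finite set, $Z$ is locally a graph of slope at most $1$ over one of the two axes, say over $z_1=x_1+iy_1$. On such a graph $\Delta h\ge4$, so $\partial^2_{x_1}h\ge2$ or $\partial^2_{y_1}h\ge2$ at each point. By symmetry it suffices to consider the part of $Z\cap\{|h|\le C\delta\}$ where the first inequality holds. Its slice by $\{y_1=\mathrm{const}\}$ is a semialgebraic subset of $\mathbb R^3$, defined by a bounded number of polynomials of degree $O(d)$. By the Thom-Milnor bound it has $O(d^3)$ components. Each of them is a graph over an interval on which $h''\ge2$ and $|h|\le C\delta$, so this interval has length $\lesssim\delta^{1/2}$. Hence $\sigma(Z^\delta)\lesssim d^3\delta^{3/2}$, and $\tau(\sigma)=3/2$.
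\end{example}

For the Hessian equation of order $m$, scaling suggests the following statement, which we cannot prove when $1<m<n$.

\smallskip
{\it Question:} Let $\mu$ have compact support. Is its uniform exponent for the $m$-Hessian equation the supremum of those $\alpha<1$ for which there is $A$ such that
\[
\mu\big(B(x,r)\cap Z^\delta\big)\le A\,(\deg Z)^A\,r^{2(n-m)}\,\delta^{m\alpha}
\]
for all $x$, all $Z$ and all $\delta\le r\le1$?

\end{document}
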